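\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts,fullpage,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eH}{\mathcal{H}}
\newcommand{\eB}{\mathcal{B}}
\newcommand{\eK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\limset}{limset}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{Thm}{Theorem}
\newtheorem*{Theorem}{Theorem}
\newtheorem{Co}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{rem}[prop]{Remark}

\begin{document}

\title{Equivariant Cell-Like and Acyclic Equivalences of CAT(0) Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bestvina asked whether any two boundaries of a CAT(0) group $G$ are related by $G$-equivariant cell-like maps. We prove that they are when $G$ is a right-angled Artin group or a Coxeter group, with no restriction on the CAT(0) spaces on which $G$ acts.

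For an arbitrary CAT(0) group we prove the corresponding statement with finite coefficients. Any two boundaries are equivariant quotients of a single finite-dimensional compactum, by maps whose point preimages are acyclic modulo every prime and have no integral cohomology above degree one.
\end{abstract}

\maketitle

\section{Introduction}

The visual boundary of a CAT(0) space is not determined by a group acting geometrically on that space. The first example, due to Croke and Kleiner \cite{CK}, is a right-angled Artin group on four generators, and Wilson \cite{Wilson} showed that this group has uncountably many boundaries. The shape of the boundary does depend only on the group \cite{Geoghegan,Bestvina,Ontaneda}. A shape equivalence, however, supplies no actual maps, and so it gives little means of comparing the two boundary actions. Bestvina \cite[Question 2.6]{Questions} proposed a more concrete kind of uniqueness. Its equivariant form is recorded by Guilbault and Mooney \cite{GM1}.\medskip

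\noindent\textbf{Bestvina's Equivariant Question.} \emph{Let $G$ act geometrically on CAT(0) spaces $X_1$ and $X_2$. Is there a compactum $Z$ with a $G$-action and equivariant cell-like maps}
\begin{equation}\label{span}
\partial X_1\longleftarrow Z\longrightarrow\partial X_2,
\end{equation}
\emph{or at least a finite chain of such diagrams leading from $\partial X_1$ to $\partial X_2$?}\medskip

We answer this question for all right-angled Artin groups and all Coxeter groups, and we answer its analogue with finite coefficients for all CAT(0) groups. Before stating the theorems we fix terminology, review earlier work, and describe the method.

\subsection{Cell-like and nearly cell-like maps}

A \emph{compactum} is a compact metrizable space. A nonempty compactum $F$ is \emph{cell-like} if every map from $F$ to a finite complex is null-homotopic; equivalently, $F$ has the shape of a point. We call a nonempty compact Hausdorff space $F$ \emph{nearly cell-like} if the same holds for maps to those finite complexes whose components have finite fundamental group. A map is cell-like, or nearly cell-like, if all of its point preimages are. Such maps are surjective.

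A nearly cell-like space $F$ is connected. Using finite skeleta of Eilenberg--MacLane spaces as targets, we also see that
\begin{equation}\label{acyclic}
\check H^k(F;\Z/m)=0\quad(k\ge1,\ m\geq 2),\qquad \check H^k(F;\Z)=0\quad(k\ge2).
\end{equation}
The remaining group $\check H^1(F;\Z)$ is then a rational vector space. By the Vietoris--Begle Theorem, a nearly cell-like map induces isomorphisms on cohomology with finite coefficients over every closed subset of its range.

A cell-like map between finite-dimensional compacta is a shape equivalence \cite{Sher}. On the other hand, Ferry \cite{Ferry} showed that shape equivalent compacta need not be related by cell-like maps.

\subsection{CAT(0) groups and their boundaries}

All CAT(0) spaces below are proper. An action is \emph{geometric} if it is proper, cocompact and by isometries. We give $\ol X=X\cup\partial X$ the cone topology, and for $B\subset X$ we write $\limset B$ for the set of accumulation points of $B$ in $\partial X$. The boundary of a space with a geometric action is finite-dimensional \cite{Swenson}. Our general reference is \cite{BH}.

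For some groups all boundaries are equivariantly homeomorphic. These include hyperbolic groups, groups with isolated flats \cite{HK}, and products of hyperbolic groups with $\Z^d$ \cite{BR}; see also \cite{Hosaka}. Without equivariance, Mooney \cite{Mooney} answered Bestvina's question for products of two infinite groups.

The work closest to ours is that of Guilbault and Mooney. In \cite{GM1} they proposed taking for $Z$ the \emph{schmear}, the limit set of the diagonal action on $X_1\times X_2$, and they proved that this works for $\F_m\times\Z^d$. In \cite{GM2} they used the image of the schmear in $\partial X_1\times\partial X_2$, which they call the \emph{F-set}, to settle the question for Croke--Kleiner admissible groups. These are two- and higher-dimensional analogues of graph manifold groups: graphs of groups with $\Z^2$ edge groups whose vertex groups are central extensions of hyperbolic groups by $\Z$. The class contains the example of \cite{CK}. For a general CAT(0) group they proved that the point preimages of the maps from the schmear to the $\partial X_i$ are connected.

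\subsection{The strategy}

We do not try to compute the schmear. For a general group we pass to a larger space that maps onto the F-set, namely a metrizable quotient of a Stone--\v Cech remainder. A theorem of Calder and Siegel \cite{CS} controls the point preimages. The idea that very large compactifications behave well with finite coefficients comes from work of Dranishnikov, Ferry and Weinberger on the Higson compactification \cite{DFW}.

To get cell-like maps we construct a closed invariant relation $R\subset\partial X_1\times\partial X_2$ by hand. Suppose that $G$ has many subsets $H$ such that $H$ and its complement $H^c$ are quasi-convex in both spaces. Declare $\xi$ and $\eta$ to be related unless they lie strictly on opposite sides of some $H$. The set of points related to a given one is then an intersection of limsets of quasi-convex sets that leave every ball, and such an intersection is cell-like. Reflections provide these subsets in a Coxeter group.

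The halfspaces of a right-angled Artin group need not be quasi-convex, because of the twisting discovered in \cite{BR}. They become quasi-convex when the centralizer of the dual generator is adjoined. The relation obtained from these enlarged halfspaces is too big, since it imposes no condition along the boundary spheres of flats. We correct it by deleting pairs that point in almost opposite directions in a flat. The meaning of ``almost'' has to become stricter as the dimension of the flat grows. The main work is to show that the result is still closed and has cell-like fibers over both factors.

\subsection{The main results}

The first theorem holds for every CAT(0) group, with or without torsion.

\begin{Thm}\label{Thm:General}
Let $G$ act geometrically on CAT(0) spaces $X_1$ and $X_2$. Then there are a finite-dimensional compactum $Z$ with a $G$-action and equivariant nearly cell-like maps $Z\to\partial X_1$ and $Z\to\partial X_2$. In particular, every point preimage is connected and satisfies \eqref{acyclic}.
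\end{Thm}

Next is the full answer for the family of groups in which the nonuniqueness of boundaries was discovered.

\begin{Thm}\label{Thm:RAAG}
Let $G$ be a right-angled Artin group, or a subgroup of finite index in one, acting geometrically on CAT(0) spaces $X_1$ and $X_2$. Then there are a finite-dimensional compactum $Z$ with a $G$-action and equivariant cell-like maps $Z\to\partial X_1$ and $Z\to\partial X_2$.
\end{Thm}

The spaces $X_i$ need not be cube complexes, or complexes of any kind. In the case of a subgroup, the actions need not extend to the Artin group.

A \emph{halfspace system} for a group $G$ is a collection $\eH$ of nonempty subsets of $G$, closed under complements and left translations, such that the number $\delta(g)$ of members containing $g$ but not $1$ is finite for every $g$ and tends to infinity as $g$ leaves finite sets. If $G$ acts geometrically on $X$, with base point $x$, we say that $\eH$ is \emph{quasi-convex in $X$} if the sets $Hx$, for $H\in\eH$, are quasi-convex with a common constant.

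\begin{Thm}\label{Thm:Halfspaces}
Let $G$ act geometrically on CAT(0) spaces $X_1$ and $X_2$, and suppose that some halfspace system for $G$ is quasi-convex in both. Then there is a closed $G$-invariant set $R\subset\partial X_1\times\partial X_2$ whose two coordinate projections are cell-like.
\end{Thm}

\begin{Co}\label{Co:Coxeter}
If $G$ is a Coxeter group, or contains one with finite index, then the conclusion of Theorem \ref{Thm:Halfspaces} holds for every pair of geometric actions of $G$ on CAT(0) spaces.
\end{Co}

\begin{rem}
In each case one diagram \eqref{span} suffices, and its middle term is finite-dimensional. We make no claim about the schmear itself. Nor do we claim that the maps in Theorem \ref{Thm:General} can always be made cell-like: the proof gives no control over the first rational cohomology of the point preimages.
\end{rem}

\section{Examples}

The following examples are not used in the proofs, but they show what the constructions do.

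\begin{example}[Quadrants]
Let $\Z^2$ act on the plane in two ways, and identify both boundaries with the circle of directions in $\Z^2\otimes\R$. The coordinate half-planes form a halfspace system. In the relation of Theorem \ref{Thm:Halfspaces}, two directions are related exactly when they lie in a common closed quadrant. So $R$ is a necklace of four squares, and each fiber is a quarter circle or a half circle.
\end{example}

\begin{example}[Twisting]
Let $\F_2\times\Z=\langle a,b\rangle\times\langle c\rangle$ act on $T\times\R$, where $T$ is the Cayley tree of $\F_2$. Following \cite{BR}, let $a$, $b$ and $c$ translate $\R$ by $0$, $1$ and $1$. Let $H$ be the set of elements with nonnegative $c$-exponent. Both $b^{-n}$ and $ab^{-n}$ lie in $H$, but the geodesic between their orbit points passes through the orbit point of $c^{-n}$, which is far from $H$. Thus $H$ is not quasi-convex.
\end{example}

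\begin{example}[Almost opposite directions]
For $\Z^2$, the relation used in the proof of Theorem \ref{Thm:RAAG} is the following. If $\xi$ is a coordinate direction, it is related to everything outside a small open neighborhood of $-\xi$. If $\xi$ lies in an open quadrant, it is related to everything outside a small open neighborhood of the opposite closed quadrant. These fibers are arcs. The fibers over the other factor are closed half circles and complements of open quadrants, so they are arcs too. This relation is loose enough to absorb the twisting that occurs when the plane sits inside a larger group.
\end{example}

\section{Preliminaries}

\subsection{Cell-Like Sets at Infinity}

A subset $K$ of a CAT(0) space is \emph{$\rho$-quasi-convex} if every geodesic with endpoints in $K$ lies in the closed $\rho$-neighborhood of $K$. Passing to limits, the same is then true of every ray from a point of $K$ to a point of $\limset K$.

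\begin{lemma}\label{le:celllike}
Let $\eK$ be a family of $\rho$-quasi-convex subsets of a CAT(0) space $X$. Suppose that every finite subfamily has a common point, and that no point of $X$ is within distance $\rho$ of every member. Then $F=\bigcap_{K\in\eK}\limset K$ is cell-like.
\end{lemma}

\begin{proof}
Let $K^+$ be the closure in $\ol X$ of the closed $\rho$-neighborhood of $K$. Then $F=\bigcap K^+$, so $F$ is nonempty by compactness. A map from $F$ to a finite complex extends over a neighborhood $U$ of $F$ in $\ol X$, and $U$ contains some finite intersection $K_1^+\cap\dots\cap K_n^+$. Choose $x\in K_1\cap\dots\cap K_n$. Every ray from $x$ to a point of $F$ lies in each $K_j^+$. Hence sliding along these rays contracts $F$ in $U$, and the map is null-homotopic.
\end{proof}

\begin{lemma}\label{le:compose}
Let $Y_1\leftarrow R_1\to Y\leftarrow R_2\to Y_2$ be equivariant cell-like maps between finite-dimensional compacta. Then the fiber product $Z=R_1\times_YR_2$ is finite-dimensional, and the maps $Z\to Y_i$ are equivariant and cell-like.
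\end{lemma}

\begin{proof}
The space $Z$ is closed in $R_1\times R_2$. The point preimages of $Z\to R_1$ are point preimages of $R_2\to Y$. So a point preimage of $Z\to Y_1$ admits a cell-like map onto a point preimage of $R_1\to Y_1$, and it is cell-like by \cite{Sher}. The same applies to $Y_2$.
\end{proof}

\subsection{Notes on Convex Sets and Centralizers}\label{sub:convex}

For a closed convex set $K$ we write $\partial K=\limset K$. If closed convex sets $K_\alpha$ have a common point, then $\partial\bigcap K_\alpha=\bigcap\partial K_\alpha$, as one sees by using rays from that point.

Let $Y$ be a CAT(0) space and $E$ a Euclidean space of positive dimension. Then $\partial(Y\times E)$ is the join $\partial Y*\partial E$. We represent its points by pairs $(y,t)\ne(0,0)$, taken up to positive scaling, where $t\in E$ and $y$ is a point of the open cone on $\partial Y$ with radial coordinate $|y|$. We speak of \emph{unit coordinates} if $|y|^2+|t|^2=1$. In unit coordinates, the Tits angle between $(y,t)$ and $(0,u)$ has cosine $\langle t,u\rangle$.

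Call a subset of $\partial Y*\partial E$ \emph{saturated} if it has the form $W*\partial E$, with $W\subset\partial Y$ closed and possibly empty. Intersections of saturated sets are saturated. One stays inside a saturated set on changing $t$ and multiplying $y$ by a nonnegative number.

\begin{lemma}\label{le:saturated}
Let $K$ and $Y\times E$ be closed convex subsets of a CAT(0) space. If $K\cap(Y\times E)$ is nonempty and invariant under a lattice of translations of $E$, then $\partial K\cap\partial(Y\times E)$ is saturated.
\end{lemma}

\begin{proof}
The convex hull of a lattice orbit is a whole flat $\{y\}\times E$. So the intersection has the form $Y'\times E$.
\end{proof}

The next fact is well known; compare \cite{Ruane}.

\begin{lemma}\label{le:centralizer}
Let $G$ act geometrically on $X$, let $g_1,\dots,g_n\in G$, and let $c\ge0$. The centralizer of $\{g_1,\dots,g_n\}$ acts cocompactly on the closed convex set $\{x: d(x,g_jx)\le c\text{ for all }j\}$.
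\end{lemma}

\begin{proof}
Let $B$ be a compact set with $GB=X$. As $g$ ranges over the elements for which $gB$ meets the given set, the tuple $(g^{-1}g_jg)_j$ takes only finitely many values, by properness. Two elements giving the same tuple lie in the same right coset of the centralizer.
\end{proof}

\section{Arbitrary CAT(0) Groups}

In this section we prove Theorem \ref{Thm:General}. Call a finite complex \emph{admissible} if its components have finite fundamental groups. We write $\beta L$ for the Stone--\v Cech compactification of $L$, and $[L,K]$ for the set of homotopy classes of maps.

\begin{Theorem}[Calder--Siegel \cite{CS}]
If $L$ is a finite-dimensional metrizable space and $K$ is a connected finite complex with finite fundamental group, then restriction $[\beta L,K]\to[L,K]$ is a bijection.
\end{Theorem}

\subsection{The Stone--\v Cech Remainder}

Fix base points $x_i\in X_i$. Cover $X_i$ by open balls of a fixed large radius about the points $gx_i$, and let $N_i$ be the nerve of this cover, with vertex set $G$. It is a locally finite, finite-dimensional complex on which $G$ acts geometrically, and it is contractible by the Nerve Theorem. Put $N=N_1$. Since $N$ is contractible and cocompact, it is uniformly contractible: for every $r$ there is an $r'$ such that each set of diameter at most $r$ contracts in its $r'$-neighborhood.

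Extending $g\mapsto gx_i$ over one skeleton at a time gives a continuous quasi-isometry $f_i:N\to X_i$. In the same way, the identity of $G$ extends to a map $N_i\to N$ under which simplices have uniformly bounded images. Composing with a map $X_i\to N_i$ given by a partition of unity, we obtain a continuous map $k_i:X_i\to N$. Both $f_ik_i$ and $k_if_i$ move points a bounded distance. By uniform contractibility, $k_if_i$ is homotopic to the identity through a homotopy whose tracks have bounded diameter.

\begin{lemma}\label{le:local}
Let $\xi\in\partial X_i$ and let $U$ be a neighborhood of $\xi$ in $\ol{X_i}$. There is a closed neighborhood $V\subset U$ of $\xi$ such that $f_i^{-1}(V)$ contracts in $f_i^{-1}(U)$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the ray from $x_i$ to $\xi$. Let $V_T$ be the set of $z\in\ol{X_i}$ such that the geodesic from $x_i$ to $z$ has length at least $T$ and is within distance $1$ of $\gamma(T)$ at time $T$. This is a closed neighborhood of $\xi$. We can contract $V_T\cap X_i$ within its $1$-neighborhood, by sliding back along geodesics to time $T$ and then moving straight to $\gamma(T)$.

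To contract $f_i^{-1}(V_T)$, first apply the homotopy from the identity to $k_if_i$, and then apply the $k_i$-image of the contraction just described. The $f_i$-image of the whole homotopy lies in the $c$-neighborhood of $V_T\cap X_i$, with $c$ independent of $T$. By convexity of the metric, this neighborhood and $V_T$ lie in $U$ when $T$ is large.
\end{proof}

Let $M=\beta N-N$. This is a compact Hausdorff $G$-space with $\dim M\le\dim\beta N=\dim N$. Extend $f_i$ to $\bar f_i:\beta N\to\ol{X_i}$. Since $f_i$ is a quasi-isometry, $M=\bar f_i^{-1}(\partial X_i)$ and the restriction $\psi_i:M\to\partial X_i$ is onto. It is equivariant, because $f_i\circ g$ and $g\circ f_i$ are a bounded distance apart for each $g\in G$.

\begin{prop}\label{prop:remainder}
The maps $\psi_i:M\to\partial X_i$ are nearly cell-like.
\end{prop}

\begin{proof}
Let $F=\psi_i^{-1}(\xi)$ and let $u:F\to K$ be a map to an admissible complex. It extends over a neighborhood of $F$ in $\beta N$, hence over $\bar f_i^{-1}(U)$ for some neighborhood $U$ of $\xi$. Choose $V$ by Lemma \ref{le:local} and put $L=f_i^{-1}(V)$. Then $u|_L$ is null-homotopic; in particular its image lies in one component of $K$. Since $L$ is closed in the normal space $N$, its closure in $\beta N$ is $\beta L$. This closure contains $F$ and lies in $\bar f_i^{-1}(U)$. By the Calder--Siegel Theorem, $u$ is null-homotopic on $\beta L$, and therefore on $F$.
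\end{proof}

\subsection{A Metrizable Quotient}

Metrizable quotients of $M$ correspond to separable closed unital subalgebras of $C(M,\R)$. We say that one quotient \emph{dominates} another if its algebra contains that of the other. Any countable family of metrizable quotients is dominated by a single one, and $M$ is the inverse limit of all of them. We use the following standard facts, in which $K$ is a finite complex; see \cite{MS} for (a) and (b), and \cite{Engelking} for (c) and (d).
\begin{itemize}
\item[(a)] If $Y$ is an inverse limit of compact Hausdorff spaces $Y_\alpha$, then $[Y,K]=\varinjlim[Y_\alpha,K]$.
\item[(b)] If $Y$ is a compactum, then $[Y,K]$ is countable.
\item[(c)] Each metrizable quotient of $M$ is dominated by one of dimension at most $\dim M$. This is the Marde\v si\'c Factorization Theorem.
\item[(d)] An inverse limit of compacta of dimension at most $n$ has dimension at most $n$.
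\end{itemize}

\begin{proof}[Proof of Theorem \ref{Thm:General}]
Let $\eB_i$ be a countable family of closed subsets of $\partial X_i$ that contains a neighborhood basis at each point. If a space $Y$ maps to $\partial X_i$, write $Y|V$ for the preimage of $V\subset\partial X_i$.

Let $Z_0$ be the image of $M$ in $\partial X_1\times\partial X_2$. Suppose that a metrizable quotient $Z_k$ dominating $Z_0$ has been chosen. By (b), there are only countably many triples consisting of a set $V$ in $\eB_1$ or $\eB_2$, an admissible simplicial complex $K$, and a class in $[Z_k|V,K]$ that becomes trivial on $M|V$. By (a), each such class already becomes trivial over $V$ in some metrizable quotient. Using (c), choose a metrizable quotient $Z_k'$ of dimension at most $\dim N$ that dominates $Z_k$ and in which all of these classes become trivial. Let $Z_{k+1}$ be the quotient whose algebra is generated by the $G$-translates of the algebra of $Z_k'$.

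Put $Z=\varprojlim Z_k=\varprojlim Z_k'$. This is a compactum with a $G$-action and equivariant surjections to the $\partial X_i$. By (d) it is finite-dimensional.

Let $\xi\in\partial X_i$, and let $u:Z|\{\xi\}\to K$ be a map to an admissible complex. By (a), $u$ is homotopic to the pullback of a map $u':Z_k|\{\xi\}\to K$ for some $k$. Extend $u'$ over $Z_k|U$ for a neighborhood $U$ of $\xi$. By Proposition \ref{prop:remainder}, $u'$ becomes null-homotopic on $M|\{\xi\}$. By (a) again, it does so on $M|V$ for some neighborhood $V\in\eB_i$ of $\xi$ contained in $U$. By construction it then becomes null-homotopic on $Z_k'|V$. Hence $u$ is null-homotopic.
\end{proof}

\section{Quasi-Convex Halfspaces}

\begin{lemma}\label{le:deep}
Let $G$ act geometrically on $X$, with base point $x$, and let $\eH$ be a halfspace system that is quasi-convex in $X$. For every $\xi\in\partial X$ and every finite set $B\subset G$, there is an $H\in\eH$ with $H\cap B=\emptyset$ and $\xi\notin\limset(H^cx)$.
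\end{lemma}

\begin{proof}
We may assume $1\in B$. Let $\rho$ be the quasi-convexity constant, and suppose that every point of $X$ is within $D_0$ of $Gx$. Let $\gamma$ be the ray from $x$ to $\xi$, and choose $g_k$ with $d(g_kx,\gamma(k))\le D_0$. Put $B'=\{g:d(x,gx)\le\rho+D_0\}$.

Say that $H$ \emph{cuts} a set if it contains some but not all of its elements. Only finitely many members of $\eH$ cut $B$, and the number that cut $g_kB'$ is finite and independent of $k$. Since $\delta(g_k)\to\infty$, for large $k$ some $H$ contains $g_k$, omits $1$, and cuts neither set. Then $H\cap B=\emptyset$ and $g_kB'\subset H$. If $\xi$ were in $\limset(H^cx)$, then $\gamma(k)$ would be within $\rho$ of $H^cx$, and $H^c$ would meet $g_kB'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Halfspaces}]
Choose base points $x_i\in X_i$, write $\Lambda_i(H)=\limset(Hx_i)$, and put
\[
R=\bigl\{(\xi,\eta):\text{for every }H\in\eH,\ \xi\in\Lambda_1(H^c)\text{ or }\eta\in\Lambda_2(H)\bigr\}.
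\]
This set is closed and $G$-invariant. Its fiber over $\xi$ is the intersection of the sets $\Lambda_2(H)$ for which $\xi\notin\Lambda_1(H^c)$. If $g_kx_1\to\xi$, then each of these $H$ contains all but finitely many $g_k$, so any finitely many of them have a common element. By Lemma \ref{le:deep}, the sets $Hx_2$ include some that are arbitrarily far from $x_2$. So the fiber is cell-like by Lemma \ref{le:celllike}. Since $\eH$ is closed under complements, the definition of $R$ is symmetric in the two spaces, and the fibers over $\partial X_2$ are cell-like as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Co:Coxeter}]
Let $W$ be a Coxeter group, with length function $\ell$. For each reflection $r$, take the set $\{w:\ell(rw)>\ell(w)\}$ and its complement. These form a halfspace system $\eH$ with $\delta=\ell$. An edge $\{w,ws\}$ of the Cayley graph joins the two sides of $r$ exactly when $wsw^{-1}=r$; call it an $r$-edge. We recall why $\eH$ is quasi-convex in every CAT(0) space $X$ on which $W$ acts geometrically.

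Fix $x\in X$, and let $c$ be the largest displacement of $x$ by a Coxeter generator. The set $F_r=\{z:d(z,rz)\le c\}$ is convex and contains the orbit points of both ends of every $r$-edge. The centralizer of $r$ permutes the $r$-edges and acts cocompactly on $F_r$, by Lemma \ref{le:centralizer}. So if $H$ is either side of $r$, then $F_r$ lies in a bounded neighborhood of $Hx$. The bound is uniform, because there are finitely many conjugacy classes of reflections.

Suppose that every point of $X$ is within $D_0$ of $Wx$. A point within $D_0$ of both $Hx$ and $H^cx$ is within a uniform distance $D_1$ of $F_r$, since a short edge path from $H$ to $H^c$ contains an $r$-edge. Now take a geodesic with endpoints in $Hx$, and a maximal open subsegment at distance more than $D_0$ from $Hx$. The ends of this subsegment are within $D_0$ of both $Hx$ and $H^cx$. By convexity the whole subsegment is within $D_1$ of $F_r$, and hence uniformly close to $Hx$.

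Finally, let $W$ have finite index in $G$. Write $G=\bigsqcup Wg_j$ with $g_1=1$, and define $\pi(wg_j)=w$. The sets $\pi^{-1}(H)$ form a $W$-invariant family, and the union of its finitely many $G$-translates is a halfspace system for $G$. It is quasi-convex for every geometric action of $G$, since $\pi^{-1}(H)x$ is at uniformly bounded Hausdorff distance from $Hx$. Apply Theorem \ref{Thm:Halfspaces}.
\end{proof}

\section{Geometric Actions of Right-Angled Artin Groups}\label{sec:raag}

Let $A$ be a right-angled Artin group, and let $G\le A$ be a subgroup of finite index acting geometrically on a CAT(0) space $X$. Let $S$ be the universal cover of the Salvetti complex of $A$. It is a CAT(0) cube complex whose $1$-skeleton is the Cayley graph of $A$ \cite{Charney}. We will compare $\partial X$ with $\partial S$.

\subsection{The Salvetti Complex}

We use some standard facts \cite{Charney,Haglund}. The vertices on one side of a hyperplane span a convex subcomplex, and every convex subcomplex is an intersection of such. A shortest edge path crosses each hyperplane at most once. Finitely many convex subcomplexes that meet pairwise have a common vertex. A left coset of a subgroup generated by standard generators spans a convex subcomplex. Finally, the centralizer of a nontrivial power of a standard generator $s$ is generated by the standard generators that commute with $s$ \cite{Servatius}.

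A \emph{direction} is a conjugate of a standard generator or of its inverse. Up to sign, directions are the vertices of the extension graph of Kim and Koberda \cite{KK}. The oriented edge from $a$ to $a'$ is a \emph{$v$-edge} if $a'=va$. Let $P_v$ be the set of endpoints of $v$-edges. If $v=as^{\pm1}a^{-1}$, then $P_v$ is the left translate by $a$ of the centralizer of $s$. Each vertex lies in only finitely many of the sets $P_v$.

Opposite sides of a square have the same direction. So there is a \emph{height function} $h_v:A\to\Z$ with $h_v(1)=0$, which increases by $1$ along $v$-edges, decreases by $1$ along $v^{-1}$-edges, and is constant along all other edges. We have $h_{v^{-1}}=-h_v$ and
\begin{equation}\label{equivariance}
h_{gvg^{-1}}(ga)=h_v(a)+h_{gvg^{-1}}(g).
\end{equation}
The $v$-edges starting at a given height are the edges dual to one hyperplane. Thus the sides of hyperplanes are exactly the sets $\{h_v<n\}$ with $n\in\Z$. They form a halfspace system for $A$ that is quasi-convex in $S$.

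A \emph{clique} is a nonempty set of pairwise commuting directions, no two of which are inverse to each other. For a clique $J$, put $P_J=\bigcap_{v\in J}P_v$.

\begin{lemma}\label{le:directions}
Let $v$ and $w$ be directions, and let $J$ be a clique.
\begin{enumerate}
\item We have $h_v(va)=h_v(a)+1$ for all $a\in A$. If $w\ne v^{\pm1}$ commutes with $v$, then $h_v(wa)=h_v(a)$.
\item If $w$ does not commute with $v$, then $h_v$ is constant on $P_w$.
\item The set $P_J$ is nonempty. If $a\in P_J$, then $a^{-1}Ja$ consists of standard generators and their inverses, and $P_J=\langle J\rangle aA'$, where $A'$ is generated by the other standard generators that commute with $a^{-1}Ja$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $w$ commutes with $v$, then $h_v(wa)-h_v(a)$ is independent of $a$ by \eqref{equivariance}. Evaluating it at $a\in P_w$ gives (1). The set $P_w$ is connected by edges whose directions commute with $w$, which gives (2). If $v$ and $w$ commute, then $P_w$ is $v$-invariant, so $h_v$ is not constant on it, and it meets $P_v$. Hence any finitely many of the sets $P_v$, $v\in J$, have a common vertex. This bounds the size of $J$, and (3) follows.
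\end{proof}

By (3), $P_J$ is a single orbit of the centralizer of $J$ in $A$, and there are only finitely many $G$-conjugacy classes of cliques. The subcomplex spanned by $P_J$ splits as an orthogonal product with a factor $\R^J$, whose coordinates are the heights $h_v$, $v\in J$. Let $B_J\subset\partial S$ be its boundary, and write $B_v=B_{\{v\}}$. Then $B_J=\bigcap_{v\in J}B_v$, and points of $B_J$ have coordinates $(y,t)$ with $t\in\R^J$, as in Section \ref{sub:convex}.

Let $L(v,n)$ be the convex subcomplex spanned by $\{h_v<n\}$, and define the open set
\[
U(v,n)=\partial S-\partial L(v,n).
\]
It shrinks as $n$ increases. If $\xi\in U(v,n)$ and vertices $a_k$ converge to $\xi$, then $h_v(a_k)\ge n$ for all large $k$. Define the set of \emph{poles} of $\xi\in\partial S$ by
\[
I(\xi)=\{v:\xi\in U(v,n)\text{ for all }n\}.
\]

\begin{lemma}\label{le:salvetti}
Let $\xi\in\partial S$.
\begin{enumerate}
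\item If $\xi=(y,t)\in B_J$ and $v\in J$, then for each $n$ we have $\xi\in U(v,n)$ if and only if $t_v>0$.
\item If $\xi\notin B_v$, then there are a direction $w$ that does not commute with $v$ and an integer $n$ such that $h_w<n$ on $P_v$ and $\xi\in U(w,n)$.
\item If $I=I(\xi)$ is nonempty, then $I$ is a clique and $\xi\in B_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $t_v\le0$, then a ray to $\xi$ that starts at a low vertex of $P_J$ stays in $L(v,n)$. If $t_v>0$, then $h_v$ grows linearly along such a ray, so the ray leaves every neighborhood of $L(v,n)$. This proves (1).

The subcomplex spanned by $P_v$ is the intersection of the $L(w,n)$ that contain it. So if $\xi\notin B_v$, then $\xi\in U(w,n)$ for one of these. If $w$ commuted with $v$, then $P_v$ would be $w$-invariant and $h_w$ would be unbounded above on it. This proves (2).

In the situation of (2), the set $\{h_w\ge n\}$ is connected by edges and misses $P_v$. So $h_v$ is constant on it, and $v\notin I$. Therefore $\xi\in B_v$ for all $v\in I$. If $v,w\in I$, then $h_v\to\infty$ along a sequence in $P_w$ converging to $\xi$, so $v$ and $w$ commute by Lemma \ref{le:directions}(2). Clearly $w\ne v^{-1}$. This proves (3).
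\end{proof}

\subsection{Heights in $X$}

Choose a $G$-equivariant map $\iota:A\to X$. It is a quasi-isometry. Choose also a function $p:X\to A$ and a constant $D_0$ with $d(x,\iota p(x))\le D_0$ for all $x$. Fix $m\ge1$ such that $a^m\in G$ for all $a\in A$.

For a clique $J$, let $\Min(J)\subset X$ be the common minset of the elements $v^m$, $v\in J$. By the Flat Torus Theorem \cite[II.7.1]{BH}, it is nonempty, closed and convex, and it splits as $Y_J\times E_J$. The elements $v^m$ act trivially on $Y_J$ and generate a lattice of translations of the Euclidean space $E_J$. Let $me_v$ be the translation vector of $v^m$. We write vectors of $E_J$ in the resulting basis as $t=\sum_{v\in J}t_ve_v$. This basis need not be orthogonal.

Put $C_J=\partial\Min(J)$ and $C_v=C_{\{v\}}$, so that $C_J=\bigcap_{v\in J}C_v$. By Lemma \ref{le:centralizer}, the centralizer of $J$ in $G$ acts cocompactly on $\Min(J)$. It has finitely many orbits in $P_J$. Hence $\iota(P_J)$ is at finite Hausdorff distance from $\Min(J)$, and
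\[
C_J=\limset\iota(P_J).
\]
The bound on the Hausdorff distance is uniform, since there are finitely many $G$-classes of cliques.

Extend the height functions to $X$ by $h_v(x)=h_v(p(x))$. Fix $\kappa\ge1$ so that, for all cliques $J$ and all $v\in J$,
\begin{equation}\label{kappa}
|h_v(x)-h_v(x')|\le\kappa\,d(x,x')+\kappa,\qquad |e_v|\le\kappa,\qquad |t_v|\le\kappa|t|
\end{equation}
whenever $x,x'\in X$ and $t\in E_J$.

Suppose that $\iota a$ and $\iota a'$ are both within $D_0+1$ of $x$, and that $h_v(a)\ne h_v(a')$. Then a shortest edge path from $a$ to $a'$ has bounded length and meets $P_v$. So $x$ lies within a uniform distance $D>0$ of $\Min(\{v\})$. Let $M_v$ be the closed $D$-neighborhood of $\Min(\{v\})$. This is a convex set with boundary $C_v$, and each point of $X$ lies in only finitely many of the $M_v$. By the choice of $D$, on $X-M_v$ the function $h_v$ is locally constant, satisfies $h_v(\iota a)=h_v(a)$, and obeys \eqref{equivariance} for $g\in G$.

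The function $h_v$ extends to a locally constant function on $\ol X-\ol{M_v}$. Indeed, a geodesic from a base point in $M_v$ never returns to $M_v$ after leaving it, so its height is constant from then on, and nearby geodesics have the same eventual height. In particular,
\begin{equation}\label{limitheight}
\text{if }\iota a_k\to\eta\notin C_v,\text{ then }h_v(a_k)=h_v(\eta)\text{ for all large }k.
\end{equation}

The enlarged halfspaces mentioned in the introduction are the sets
\[
K(v,n)=M_v\cup\{x\in X-M_v:h_v(x)\ge n\}.
\]

\begin{lemma}\label{le:K}
The set $K(v,n)$ is closed and convex, it contains $\iota a$ whenever $h_v(a)\ge n$, and
\[
\partial K(v,n)=C_v\cup\{\eta\in\partial X-C_v:h_v(\eta)\ge n\}.
\]
\end{lemma}

\begin{proof}
A geodesic with endpoints in $K(v,n)$ meets $M_v$ in a subsegment, possibly empty. Each remaining piece contains an endpoint and has constant height. This proves convexity. The other statements follow from the local constancy of $h_v$.
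\end{proof}

\subsection{Almost Opposite Directions}

Let $J$ be a clique, and let $\eta\in C_J$ have unit coordinates $(y,t)$. For $L\subset J$, possibly empty, let $Q_L\subset E_J$ be the cone spanned by the vectors $-e_v$, $v\in L$, and put
\[
\sigma_L(\eta)=\sqrt{|y|^2+\dist(t,Q_L)^2}.
\]
Then $\sigma_\emptyset=1$. If $L$ is nonempty, then in terms of the Tits angle
\begin{equation}\label{sine}
\sigma_L(\eta)=\sin\min\{\pi/2,\angle(\eta,\partial Q_L)\}.
\end{equation}
So $\sigma_L(\eta)$ does not depend on the clique $J\supset L$ used to compute it. Set
\[
\eps_k=(1+2\kappa^2)^{-k},\qquad O_J=\{\eta\in C_J:\sigma_J(\eta)<\eps_{|J|}\}.
\]
The points of $O_J$ are those that we regard as almost opposite to $J$. Note that $O_J$ is open in $C_J$, but usually not in $\partial X$.

Say that a clique $J$ is \emph{minimal for $\eta$} if $\eta\in O_J$ and $\eta\notin O_L$ for every clique $L\subsetneq J$. If $\eta\in O_J$, then some clique contained in $J$ is minimal for $\eta$.

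\begin{lemma}\label{le:negative}
Let $J$ be minimal for $\eta$. Suppose that $\eta\in C_L$ for a clique $L\supset J$, and let $(y,t)$ be its unit coordinates there. Then $t_v<-\kappa\eps_{|J|}$ for all $v\in J$.
\end{lemma}

\begin{proof}
Put $\eps=\eps_{|J|}$ and suppose that $t_v\ge-\kappa\eps$. Let $t^*$ be the point of $Q_J$ nearest to $t$. Since $|t-t^*|<\eps$, we get $-2\kappa\eps\le t^*_v\le0$ from \eqref{kappa}. So the point $t^*-t_v^*e_v$ of $Q_{J-\{v\}}$ is within $2\kappa^2\eps$ of $t^*$. It follows that
\[
\sigma_{J-\{v\}}(\eta)<(1+2\kappa^2)\eps=\eps_{|J|-1}.
\]
If $|J|=1$, this says that $1<1$. Otherwise it contradicts minimality.
\end{proof}

The next proposition is the reason for the choice of the $\eps_k$: for a minimal clique, twisting is too weak to change the sign of a height.

\begin{prop}\label{prop:descend}
Let $J$ be minimal for $\eta$, and let $x_k\to\eta$ be a sequence in a bounded neighborhood of $\Min(J)$. Then $h_v(x_k)\to-\infty$ for every $v\in J$.
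\end{prop}

\begin{proof}
By \eqref{kappa} we may assume that $x_k=(y_k,t^k)\in Y_J\times E_J$. Fix $o=(y_0,0)$. Choose $z_k$ in the group generated by the $w^m$, $w\in J$, so that $z_ko$ is within a bounded distance of $(y_0,t^k)$. By Lemma \ref{le:directions}(1) and the equivariance of $\iota$, we have $h_v(z_ko)=t^k_v+O(1)$. So \eqref{kappa} gives
\[
h_v(x_k)\le t^k_v+\kappa\,d(y_0,y_k)+O(1).
\]
Let $(y,t)$ be the unit coordinates of $\eta$ in $C_J$. After division by $d(o,x_k)$, the right side converges to $t_v+\kappa|y|$. This is negative by Lemma \ref{le:negative}, because $|y|\le\sigma_J(\eta)<\eps_{|J|}$.
\end{proof}

\begin{lemma}\label{le:minimal}
Let $J$ be minimal for $\eta$.
\begin{enumerate}
\item If $\eta\in C_w$, then $w$ commutes with every element of $J$.
\item Every clique $J'$ with $\eta\in O_{J'}$ contains $J$.
\item If $\eta_k\to\eta$, and $\eta_k\in\partial K(v,0)$ for all $k$ and all $v\in J$, then $\eta_k\in O_J$ for all large $k$.
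\end{enumerate}
\end{lemma}

\begin{proof}
(1) A ray to $\eta$ in $\Min(J)$ stays within a bounded distance of $\iota(P_w)$. If $w$ did not commute with some $v\in J$, then $h_v$ would be bounded along this ray, by Lemma \ref{le:directions}(2). This contradicts Proposition \ref{prop:descend}.

(2) It suffices to show that only one clique is minimal for $\eta$. Let $J$ and $J'$ both be minimal, labeled so that $|J|\le|J'|$. By (1), the elements of $J'$ commute with those of $J$. Let $L$ be the clique obtained from $J$ by adding each $w\in J'$ with $w^{\pm1}\notin J$. Then $\eta\in C_L$; let $(y,t)$ be its unit coordinates. With the convention $e_{w^{-1}}=-e_w$, the cone $Q_{J'}$ lies in $E_L$, and $\dist(t,Q_{J'})<\eps_{|J'|}\le\eps_{|J|}$. If $v\in J-J'$, then the $v$-coordinate is nonnegative on $Q_{J'}$. So $t_v\ge-\kappa\eps_{|J|}$, contrary to Lemma \ref{le:negative}. Hence $J\subset J'$, and $J=J'$ by minimality.

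(3) Since $O_J$ is open in $C_J$, it suffices to show that $\eta_k\in C_J$ for large $k$. If not, pass to a subsequence in which no $\eta_k$ lies in $C_J$. Let $\gamma_k$ be the ray to $\eta_k$ from a fixed point of $\Min(J)$, and let $x_k$ be its last point in the convex set $M_J=\bigcap_{v\in J}M_v$. After passing to a further subsequence, there is a single $v\in J$ such that each $\gamma_k$ is outside $M_v$ beyond $x_k$. On that part of the ray, $h_v$ is constant and equal to $h_v(\eta_k)$, which is nonnegative by Lemma \ref{le:K}. So $h_v(x_k)$ is bounded below.

On the other hand, the rays $\gamma_k$ converge to a ray in $\Min(J)$, and $M_J$ contains the $D$-neighborhood of $\Min(J)$. So the exit times tend to infinity and $x_k\to\eta$. The elements $w^m$, $w\in J$, have bounded displacement on $M_J$, so $M_J$ lies in a bounded neighborhood of $\Min(J)$ by Lemma \ref{le:centralizer}. This contradicts Proposition \ref{prop:descend}.
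\end{proof}

\section{A Relation with Cell-Like Fibers}

We keep the notation of Section \ref{sec:raag}.

\subsection{The Construction}

Let $R\subset\partial S\times\partial X$ be the set of pairs $(\xi,\eta)$ satisfying the following two conditions.
\begin{itemize}
\item[(R1)] For every direction $v$ and integer $n$, if $\xi\in U(v,n)$, then $\eta\in\partial K(v,n)$.
\item[(R2)] For every clique $J\subset I(\xi)$, we have $\eta\notin O_J$.
\end{itemize}
By \eqref{equivariance}, an element $g\in G$ carries $U(v,n)$ and $K(v,n)$ to $U(v',n')$ and $K(v',n')$ for the same pair $(v',n')$. It also carries $O_J$ to $O_{gJg^{-1}}$. So $R$ is $G$-invariant.

\begin{lemma}\label{le:inB}
If $(\xi,\eta)$ satisfies \textup{(R1)} and $J$ is minimal for $\eta$, then $\xi\in B_J$.
\end{lemma}

\begin{proof}
Suppose that $\xi\notin B_v$ for some $v\in J$, and take $w$ and $n$ from Lemma \ref{le:salvetti}(2). Since $w$ does not commute with $v$, Lemma \ref{le:minimal}(1) gives $\eta\notin C_w$. Since $\eta\in\limset\iota(P_v)$, we get $h_w(\eta)<n$ from \eqref{limitheight}. So $\eta\notin\partial K(w,n)$, although $\xi\in U(w,n)$. This contradicts (R1).
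\end{proof}

\begin{prop}\label{prop:closed}
The set $R$ is closed.
\end{prop}

\begin{proof}
Let $(\xi_k,\eta_k)\in R$ converge to $(\xi,\eta)$. The limit satisfies (R1), since $U(v,n)$ is open and $\partial K(v,n)$ is closed. Suppose that (R2) fails. Then some $J\subset I(\xi)$ is minimal for $\eta$. For large $k$ and all $v\in J$, we have $\xi_k\in U(v,0)$, and hence $\eta_k\in\partial K(v,0)$. By Lemma \ref{le:minimal}(3), $\eta_k\in O_J$ for large $k$.

Fix such a $k$, and choose $J'\subset J$ minimal for $\eta_k$. By Lemma \ref{le:inB}, $\xi_k\in B_{J'}$. Since $\xi_k\in U(v,0)$ for all $v\in J'$, Lemma \ref{le:salvetti}(1) shows that $J'\subset I(\xi_k)$. So $(\xi_k,\eta_k)$ violates (R2), a contradiction.
\end{proof}

\subsection{Fibers over $\partial S$}

\begin{prop}\label{prop:fiberS}
For each $\xi\in\partial S$, the set $F=\{\eta:(\xi,\eta)\in R\}$ is cell-like.
\end{prop}

\begin{proof}
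Put $I=I(\xi)$. Let $W$ be the intersection of the sets $\partial K(v,n)$ over all pairs with $\xi\in U(v,n)$. Then $F=W-\bigcup_{J\subset I}O_J$.\smallskip

\emph{Case 1: $I$ is empty.} Here $F=W$, and we apply Lemma \ref{le:celllike} with $\rho=0$. If $a_k\to\xi$, then each of the sets $K(v,n)$ in question contains $\iota a_k$ for large $k$. It remains to show that no $x\in X$ lies in all of them. By Lemma \ref{le:deep}, applied to $S$, there are infinitely many pairs $(v,n)$ with $\xi\in U(v,n)$ and $h_v(p(x))<n$. Since $\xi$ has no poles, each $v$ occurs in only finitely many of these pairs. So $x\notin M_v$ for one of them, and then $x\notin K(v,n)$.\smallskip

\emph{Case 2: $I$ is a clique.} We first show that $W$ is a saturated subset of $C_I$. For $v\in I$ we have $W\subset\bigcap_n\partial K(v,n)=C_v$, so $W\subset C_I$. Now let $\xi\in U(w,n)$. There are three possibilities.
\begin{itemize}
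\item If $w$ or $w^{-1}$ is in $I$, then $\partial K(w,n)\supset C_I$.
\item If $w$ fails to commute with some element of $I$, then $h_w$ is constant on $P_I$. Its value is at least $n$, since $\xi\in B_I$. So again $\partial K(w,n)\supset C_I$.
\item Otherwise $I\cup\{w\}$ is a larger clique. Then $K(w,n)$ meets $\Min(I)$, and it is invariant under $v^m$ for all $v\in I$ by Lemma \ref{le:directions}(1). So $\partial K(w,n)\cap C_I$ is saturated by Lemma \ref{le:saturated}.
\end{itemize}
Thus $W$ is saturated.

We now contract $F$. Let $Q=Q_I$, and let $Q^\circ=\{u\in E_I:\langle u,q\rangle\le0\text{ for all }q\in Q\}$ be its polar cone. Since $Q$ is a simplicial cone of full dimension, so is $Q^\circ$. Write $t\in E_I$ as $t^*+t^\circ$, where $t^*$ is the nearest point of $Q$. Then $t^\circ\in Q^\circ$ and $t^\circ\perp t^*$. Consider the homotopy
\[
(y,t)\longmapsto\bigl(y,(1-s)t^*+t^\circ\bigr),\qquad 0\le s\le1.
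\]
It is well defined on $F$, because $(y,t^\circ)\ne(0,0)$ outside $O_I$, and it stays in $W$. For $s<1$, put $\lambda=1/(1-s)$. The cosine of the angle between the moving point and a unit vector $q\in Q$ is
\[
\frac{\langle t^*,q\rangle+\lambda\langle t^\circ,q\rangle}{\sqrt{|t^*|^2+\lambda^2(|y|^2+|t^\circ|^2)}}.
\]
As $\lambda$ grows, the numerator does not increase and the denominator increases. So the positive part of this cosine does not increase. By \eqref{sine}, no function $\sigma_J$ with $J\subset I$ decreases during the homotopy, which therefore stays in $F$.

The homotopy ends in the set $T=\{(y,u)\in W:u\in Q^\circ\}$. Every $\sigma_J$ with $J\subset I$ equals $1$ on $T$, so $T\subset F$. Choose a nonzero $u_0\in Q^\circ$. Since $Q^\circ$ is convex and contains no line, $(y,u)\mapsto((1-s)y,(1-s)u+su_0)$ contracts $T$ to the point $(0,u_0)\in T$. Hence $F$ is nonempty and contractible.
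\end{proof}

\subsection{Fibers over $\partial X$}

\begin{prop}\label{prop:fiberX}
For each $\eta\in\partial X$, the set $F=\{\xi:(\xi,\eta)\in R\}$ is cell-like.
\end{prop}

\begin{proof}
Let $\mathcal L$ be the family of subcomplexes $L(v,n)$ for which $\eta\notin C_v$ and $h_v(\eta)<n$. By Lemma \ref{le:K}, the set of $\xi$ such that $(\xi,\eta)$ satisfies (R1) is $V=\bigcap_{L\in\mathcal L}\partial L$.\smallskip

\emph{Case 1: $\eta$ lies in no $O_J$.} Here $F=V$, and we again apply Lemma \ref{le:celllike} with $\rho=0$. If $\iota a_k\to\eta$, then by \eqref{limitheight} each member of $\mathcal L$ contains $a_k$ for large $k$. Suppose that all members of $\mathcal L$ had a common point. Then they would have a common vertex $a$. Using both $v$ and $v^{-1}$, we would get
\begin{equation}\label{sameheight}
h_v(a)=h_v(\eta)\quad\text{whenever }\eta\notin C_v.
\end{equation}

For the moment allow the empty clique, with $P_\emptyset=A$ and $C_\emptyset=\partial X$. Choose $J$ maximal subject to $a\in P_J$ and $\eta\in C_J$. Take $a_k\in P_J$ with $\iota a_k\to\eta$. As in Lemma \ref{le:directions}(3), write $a_k=z_kab_k$ with $z_k\in\langle J\rangle$ and $b_k\in A'$.

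If $b_k=1$ infinitely often, then $J$ is nonempty and $\eta\in\partial E_J$. After inverting some elements of $J$, we get a clique $J'$ with $\sigma_{J'}(\eta)=0$. This is excluded in Case 1.

So we may assume that all $b_k\ne1$. Choose a shortest edge path from $a$ to $ab_k$. After passing to a subsequence, the first edges of these paths all have the same direction $w$. Then $a\in P_w$, and $J\cup\{w\}$ is a clique larger than $J$. The path does not recross the hyperplane dual to its first edge, so
\[
h_w(a_k)=h_w(ab_k)>h_w(a).
\]
By \eqref{limitheight} and \eqref{sameheight}, this forces $\eta\in C_w$, which contradicts the maximality of $J$. Hence $\mathcal L$ has empty intersection, and $F$ is cell-like.\smallskip

\emph{Case 2: some clique $J$ is minimal for $\eta$.} By Lemma \ref{le:inB}, $V\subset B_J$. We check that $V$ is saturated. Let $L(w,n)\in\mathcal L$. Neither $w$ nor $w^{-1}$ is in $J$, since $\eta\notin C_w$. If $w$ fails to commute with some element of $J$, then $h_w$ is constant on $P_J$, with value $h_w(\eta)<n$, and so $\partial L(w,n)\supset B_J$. If $w$ commutes with all of $J$, then $L(w,n)$ is $\langle J\rangle$-invariant, and it meets the $w$-invariant set $P_J$. In that case $\partial L(w,n)\cap B_J$ is saturated by Lemma \ref{le:saturated}.

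By Lemma \ref{le:minimal}(2), condition (R2) for the pair $(\xi,\eta)$ says only that $J\not\subset I(\xi)$. So Lemma \ref{le:salvetti}(1) gives
\[
F=\{(y,t)\in V:t_v\le0\text{ for some }v\in J\}.
\]
Let $u_0=(-1,\dots,-1)\in\R^J$. The homotopy $(y,t)\mapsto((1-s)y,(1-s)t+su_0)$ never passes through $(0,0)$, and it contracts $F$ in itself to the point $(0,u_0)\in F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:RAAG}]
Apply the construction to $X_1$ and to $X_2$. By Propositions \ref{prop:closed}, \ref{prop:fiberS} and \ref{prop:fiberX}, we obtain compact $G$-invariant sets $R_i\subset\partial S\times\partial X_i$ for which all four projections in the diagram
\[
\partial X_1\longleftarrow R_1\longrightarrow\partial S\longleftarrow R_2\longrightarrow\partial X_2
\]
are cell-like. The three boundaries are finite-dimensional, and hence so are the $R_i$. By Lemma \ref{le:compose}, the fiber product $Z=R_1\times_{\partial S}R_2$ has the required properties.
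\end{proof}

\end{document}
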